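\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\T}{^{\sf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\begin{document}

\begin{center}
{\LARGE\bf The smallest spherical 5-designs in four dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small{\bf Abstract.}
Let $N(n,t)$ be the least size of a spherical $t$-design in $\R^n$.
We prove $N(4,5)=24$, so that the $D_4$ root system is a smallest 5-design on $S^3$.
We also prove that every 5-design with 24 points on $S^3$ consists of four regular hexagons, lying in the Hopf circles over a regular tetrahedron.
Cohn, Conway, Elkies, and Kumar proposed this classification in 2007 on the basis of numerical experiments.

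The proof uses a positive semidefinite matrix built from the moments of order four.
Together with Macaulay's bound on Hilbert functions, it forces a design with at most 24 points to be antipodal.
For 24 points, its kernel yields a unitary matrix of order 12.
We decompose this matrix into blocks of order 4 and find two sums of squares that must vanish, and from these we recover the hexagons.
No computer calculations are used.
}

\section{Introduction}

A nonempty finite subset $X$ of the unit sphere $S^{n-1}\subseteq\R^n$ is a {\em $t$-design} if each polynomial of degree at most $t$ has the same average on $X$ as on $S^{n-1}$.
It is {\em antipodal} if $X=-X$.
We write $N(n,t)$ for the least size of a $t$-design on $S^{n-1}$.

Delsarte, Goethals, and Seidel [7] showed that $N(n,5)\geq n(n+1)$.
For $n=4$ this gives 20, which is not attained.
The best bound that we know in the literature is $N(4,5)\geq 22$, due to Boyvalenkov, Danev, and Nikova [3].
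On the other side, the 24 normalized roots of $D_4$ form a 5-design, and the computer search of Sloane, Hardin, and Cara [12] found no smaller one.

The $D_4$ design can be deformed.
Identify $\R^4$ with $\C^2$, let $\omega:=e^{2\pi i/3}$, and put
\begin{equation}
z_0:=(1,0),\qquad z_k:=\big(\sqrt{1/3},\ \sqrt{2/3}\,\omega^k\big)\quad(k=1,2,3).
\end{equation}
For complex numbers $\gamma_0,\ldots,\gamma_3$ of absolute value 1, define
\begin{equation}\label{family}
H(\gamma_0,\ldots,\gamma_3):=\{\gamma_ke^{j\pi i/3}z_k\mid 0\leq k\leq3,\ 0\leq j\leq5\}.
\end{equation}
This is a union of four regular hexagons, each of which can be turned in its own plane.
Up to isometry there are three parameters.
Cohn, Conway, Elkies, and Kumar [5] described these 5-designs, building on a construction of Sali [11], and their computations suggested that there are no others with 24 points.
They used this as evidence that no 24-point code on $S^3$ is universally optimal.
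That consequence has since been proved by de Laat, Leijenhorst, and de Muinck Keizer [9], with a semidefinite bound for codes.
To our knowledge, both the value of $N(4,5)$ and the classification of the designs have remained open.
We settle both.

\begin{theorem}
Every $5$-design on $S^3$ has at least $24$ points.
A set of $24$ points on $S^3$ is a $5$-design if and only if it is isometric to one of the sets \eqref{family}.
\end{theorem}

No symmetry is assumed in the theorem.
Since antipodal 5-designs on $S^3=SU(2)$ correspond to unitary 2-designs in $PU(2)$, it also describes all unitary 2-designs with 12 elements for one qubit.

The proof has two parts.
In Section 4 we show that a 5-design with at most 24 points is antipodal.
Otherwise the fifth powers of some of its points would be linearly dependent.
Such a dependence requires many points compared with the number of conditions they impose on quadrics, while the matrix of Section 2 allows only few.
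Studying dependent powers through Hilbert functions is an established technique (cf.\ [1], [2]).
The antipodal sizes 20 and 22 are then easy to exclude by arguments of a known type (cf.\ Reznick [10], and Glazyrin and Nozaki [8] for even strength).

In Section 5 we attach a complex number of absolute value 1 to each of the twelve lines of a 24-point design.
We show that these numbers are invariant under multiplication by $\omega$, and we deduce that the design contains a regular hexagon.
The block decomposition used there is a small case of the Szeg\H{o} recursion for matrix-valued measures on the circle (cf.\ [6]), but we derive what we need directly.
In Section 6 we show that one hexagon forces the other three.

\section{The matrix $K$}

For a finite set $Y\subseteq S^3$, let $m_k(Y)$ be the dimension of the space of functions on $Y$ that are restrictions of forms of degree $k$.
So $m_2(Y)\leq10$, and $m_2(Y)\leq 6$ if $Y$ lies in a linear hyperplane.

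Let $X$ be a 5-design on $S^3$ and let $N:=|X|$.
Define the $X\times X$ matrix $K$ by
\begin{equation}
K_{x,y}:=12\ip xy^2-2.
\end{equation}

\begin{proposition}\label{proj}
The matrix $K/N$ is the orthogonal projection of $\R^X$ onto the space of restrictions of quadratic forms. Its rank is $10$.
\end{proposition}

\begin{proof}
Let $q(y)=y\T Sy$ with $S$ symmetric, and let $x\in S^3$.
The averages of $q(y)$ and $\ip xy^2q(y)$ over $y\in S^3$ are $\frac14\tr S$ and $\frac1{24}(\tr S+2q(x))$.
Hence $K/N$ fixes the restriction of $q$.
Moreover, $K$ is symmetric and its columns are restrictions of quadratic forms.
Finally, if $q\neq0$, then $q^2$ has positive average, so $q$ does not vanish on $X$.
\end{proof}

\begin{proposition}\label{count}
{\rm(i)} Each $Y\subseteq X$ satisfies $|Y|\leq\frac N{10}m_2(Y)$.
If equality holds, then $\ip xy^2=\frac16$ for all $x\in Y$ and $y\in X\setminus Y$.

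{\rm(ii)} A $2$-dimensional subspace contains at most $N/4$ points of $X$.
\end{proposition}

\begin{proof}
The $Y\times Y$ submatrix of $K/N$ has trace $10|Y|/N$, rank at most $m_2(Y)$, and eigenvalues in $[0,1]$.
This gives the inequality in (i).
In case of equality the submatrix is itself a projection, and then the $Y\times(X\setminus Y)$ submatrix of $K/N$ is zero.

For (ii), let $s(x)$ be the squared distance from $x$ to the subspace.
On $S^3$, the function $s$ is uniformly distributed on $[0,1]$.
So $\sum_{x\in X}(1-\frac32s(x))^2=N/4$, and each point in the subspace contributes 1 to this sum.
\end{proof}

For completeness we include the known direction of the theorem.

\begin{proposition}\label{easy}
Each set \eqref{family} is a $5$-design.
\end{proposition}

\begin{proof}
Let $f$ be a polynomial of degree at most 5, and let $\bar f(z)$ be the average of $f(\gamma z)$ over all $\gamma\in\C$ with $|\gamma|=1$.
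The average of $f$ over the $k$-th hexagon is $\bar f(z_k)$.
Now $\bar f$ is a polynomial of degree at most 2 in the entries of $zz^*$.
The Hopf map $z\mapsto zz^*$ carries the uniform measure on $S^3$ to the uniform measure on a 2-sphere.
Since $|z_k^*z_l|^2=\frac13$ for $k\neq l$, it carries $z_0,\ldots,z_3$ to a regular tetrahedron, which is a 2-design.
\end{proof}

\section{Preliminaries}

\subsection{Notation}

For a complex matrix $M$, we write $M^*$ for its conjugate transpose and put $\|M\|^2:=\tr M^*M$.
Orthogonality in $\C^m$ refers to the Hermitian inner product.
Points of $\R^4$ are column vectors, and $x\T v$ is linear in $v\in\C^4$.

\subsection{Hilbert functions}

Let $Y\subseteq S^3$ be a nonempty finite set of pairwise nonproportional points.
Write $m_k:=m_k(Y)$ and $h_k:=m_k-m_{k-1}$, with $h_0=1$.
Let $R$ be the real polynomial ring in four variables, and let $I$ be the ideal generated by the forms that vanish on $Y$.
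If a linear form $\ell$ has no zero on $Y$, then $\ell$ is not a zero divisor in $R/I$.
So $h_k$ is the dimension of the degree $k$ part of $R/(I+(\ell))$.

We use the following special cases of two classical theorems (see [4], Sections 4.2 and 4.3).
Let $a_k$ be the dimension of the degree $k$ part of $R'/J$, where $R'$ is a polynomial ring over a field and $J$ is a homogeneous ideal.
\begin{itemize}
\item {\em Macaulay's theorem.} If $k\geq1$ and $a_k\leq k$, then $a_{k+1}\leq a_k$. If $a_3=4$, then $a_4\leq5$.
\item {\em Gotzmann's persistence theorem.} If $J$ is generated by cubic forms, $a_3=4$, and $a_4=5$, then $a_k=k+1$ for all $k\geq3$.
\end{itemize}

\section{Reduction to twelve lines}

\begin{proposition}\label{antipodal}
A $5$-design $X$ on $S^3$ with $N\leq24$ points is antipodal.
\end{proposition}

\begin{proof}
Suppose that $X':=\{x\in X\mid -x\notin X\}$ is nonempty.
Each form of degree 5 has sum zero over $X$, and hence over $X'$.
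So the tensors $x^{\otimes5}$, $x\in X'$, are linearly dependent.
Choose a minimal subset $Y\subseteq X'$ with this property, and use the notation of Section 3.2.
Then $|Y|\geq3$ and $m_5=|Y|-1$, and there is a relation $\sum_{y\in Y}\lambda_yy^{\otimes5}=0$ with all $\lambda_y\neq0$.

Quadratic forms are orthogonal to cubic forms under the nondegenerate bilinear form $\sum_y\lambda_yf(y)g(y)$ on $\R^Y$.
Therefore $m_2+m_3\leq|Y|$.
With Proposition \ref{count}(i), we obtain
\begin{equation}\label{chain}
2m_2+h_3\ \leq\ |Y|=m_2+h_3+h_4+h_5+1\ \leq\ \tfrac{12}5m_2.
\end{equation}
In particular $\frac52h_3\leq m_2\leq10$, so $h_3\leq4$.

First let $h_3\leq3$.
Then $h_5\leq h_4\leq h_3$ by Macaulay's theorem, and \eqref{chain} gives $\frac52h_3\leq m_2\leq2h_3+1$.
So $h_3\leq2$, and $h_3=0$ would give $|Y|\leq2$.
Three cases remain.

{\em Case $h_3=1$.}
Here $m_2=3$ and $|Y|=7$.
Both $h_1$ and $h_2$ are positive and their sum is 2, so $m_1=2$.
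Thus seven points of $X$ lie in a 2-dimensional subspace, contradicting Proposition \ref{count}(ii).

{\em Case $h_3=2$.}
Here $m_2=5$ and $|Y|=12$.
So $N=24$, and equality holds in Proposition \ref{count}(i).
By Macaulay's theorem $h_1,h_2\geq2$, and hence $h_1=h_2=2$.
So $Y$ spans a 3-dimensional subspace $P$, and up to a scalar only one quadratic form on $P$ vanishes on $Y$.

For $y\in X\setminus Y$, let $y'$ be the orthogonal projection of $y$ on $P$.
The form $x\mapsto\ip x{y'}^2-\frac16\ip xx$ on $P$ is nonzero and vanishes on $Y$.
Hence the forms belonging to two points $y,z\in X\setminus Y$ are proportional.
Evaluating them at a unit vector of $P$ orthogonal to $y'$ and $z'$ shows that they are equal.
So $z'=\pm y'$.
Only four unit vectors can project to $\pm y'$, whereas $|X\setminus Y|=12$.

{\em Case $h_3=4$.}
Here $m_2=10$, $|Y|=24$, and $h_4+h_5=9$.
If $h_4\leq4$, then $h_5\leq4$, which is impossible.
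So $h_4=5$.
The space $I_3$ of cubic forms vanishing on $Y$ has dimension $20-14=6$.

We claim that these cubics have a common factor.
If not, their common zero set in complex projective 3-space has dimension at most 1.
Then we can choose a real linear form $\ell$, without zeros on $Y$, such that the plane $\ell=0$ meets this set in finitely many points.
Let $J$ be the ideal of $R':=R/(\ell)$ generated by the image of $I_3$.
The dimensions $a_k$ for $R'/J$ are then bounded.
However, $a_3=h_3=4$ and $a_4\geq h_4=5$, so $a_k=k+1$ for all $k\geq3$ by the theorems of Macaulay and Gotzmann.
This proves the claim.

As $\dim I_3>4$, the greatest common divisor of the cubics is a real linear form $g$.
Dividing by $g$ gives six independent quadratic forms that vanish on $Y_1:=\{y\in Y\mid g(y)\neq0\}$.
So $m_2(Y_1)\leq4$, while $m_2(Y\setminus Y_1)\leq6$.
Proposition \ref{count}(i) now gives $|Y|\leq9+14=23$, a contradiction.
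\end{proof}

An antipodal 5-design can be written as $X=\{\pm x_1,\ldots,\pm x_M\}$, with $N=2M$.
Put $t_{ij}:=\ip{x_i}{x_j}$.
Even polynomials have the same average on $\{x_1,\ldots,x_M\}$ as on $X$.
Hence $\sum_ix_ix_i\T=\frac M4I$, and by Proposition \ref{proj},
\begin{equation}\label{Pi}
\Pi:=\Big(\delta_{ij}-\frac{12t_{ij}^2-2}{M}\Big)_{i,j=1}^M
\end{equation}
is an orthogonal projection of rank $M-10$.
It annihilates the vector $(q(x_i))_i$ for each quadratic form $q$, and in particular the all-one vector.

\begin{proposition}\label{twelve}
$M\geq12$.
\end{proposition}

\begin{proof}
We have $M\geq10$.
If $M=10$, then $\Pi=0$, so $(t_{ij})=I+S/\sqrt6$ for an integer matrix $S$.
As $(t_{ij})$ has rank 4, the matrix $S$ has the eigenvalue $-\sqrt6$ with multiplicity 6.
Then so it has the conjugate $\sqrt6$, which is impossible for a matrix of order 10.

If $M=11$, then $\Pi$ has rank 1 and constant diagonal $\frac1{11}$.
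So $\Pi=\frac1{11}vv\T$ with $v\in\{\pm1\}^{11}$.
Such a vector $v$ is not orthogonal to the all-one vector.
\end{proof}

Propositions \ref{antipodal} and \ref{twelve} prove the first assertion of the theorem.
They also show that a 5-design with 24 points is antipodal.
In the rest of the paper, $M=12$.

\section{Finding a hexagon}

\subsection{The numbers $w_i$}

The projection $\Pi$ now has rank 2 and constant diagonal $\frac16$.
Choose an orthonormal basis $u,v$ of its image, and put $w_i:=\sqrt6(u_i+\sqrt{-1}\,v_i)$.
Then $|w_i|=1$ and $\sum_iw_i^2=0$, and \eqref{Pi} becomes
\begin{equation}\label{angles}
t_{ij}^2=\delta_{ij}+\tfrac16\big(1-\operatorname{Re}w_i\bar w_j\big).
\end{equation}
For $m\in\mathbb Z$, define
\begin{equation}
p_m:=\sum_iw_i^m,\qquad T_m:=\sum_iw_i^mx_ix_i\T,\qquad\tau_m:=\tfrac19\|T_m\|^2.
\end{equation}
Since $u$ and $v$ are orthogonal to all quadratic forms, $T_{\pm1}=0$.
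So we have
\begin{equation}
T_0=3I,\qquad T_1=T_{-1}=0,\qquad p_1=p_2=0.
\end{equation}
By \eqref{angles},
\begin{equation}
9\tau_m=\sum_{i,j}w_i^m\bar w_j^mt_{ij}^2
=12+\tfrac16|p_m|^2-\tfrac1{12}\big(|p_{m-1}|^2+|p_{m+1}|^2\big).
\end{equation}
Taking $m=2,3,4$, we find
\begin{equation}\label{tau}
2\tau_2+\tau_3-4=-\frac{|p_4|^2}{108},\qquad
\tau_4-\tau_2=\frac{2|p_4|^2-|p_5|^2}{108}.
\end{equation}
We next show that both left hand sides are nonnegative.

\subsection{A block decomposition}

Let $W$ be the unitary diagonal matrix with entries $w_1,\ldots,w_{12}$, and let $E$ be the $12\times4$ matrix with rows $x_i\T/\sqrt3$.
Then $E^*W^mE=\frac13T_m$.
In particular, $E$ is an isometry, and $V:=\im E$ is orthogonal to $WV$.
So
\begin{equation}
\C^{12}=V\oplus WV\oplus L
\end{equation}
is an orthogonal decomposition for some 4-dimensional subspace $L$.
The projection on $L$ is $Q:=I-EE^*-WEE^*W^{-1}$.
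Define
\begin{equation}
U:=\tfrac13T_2,\qquad A:=QW^2E,\qquad B:=QW^{-1}E,\qquad Z:=QWQ.
\end{equation}
Using $E^*W^{\pm1}E=0$ and $QWE=0$, we obtain
\begin{gather}
A=W^2E-EU,\qquad B=W^{-1}E-WEU^*,\label{AB}\\
A^*A=I-U^*U,\qquad B^*B=I-UU^*,\qquad B^*A=\tfrac13T_3,\label{gram}\\
ZZ^*=Q-AA^*,\qquad Z^*Z=Q-BB^*.\label{defect}
\end{gather}
As $A$ maps $\C^4$ to the 4-dimensional space $L$, the operator $AA^*$ on $L$ has the same eigenvalues as $A^*A$.
So \eqref{gram} and \eqref{defect} give
\begin{equation}\label{rank}
\rank Z=\rank U,\qquad\|Z\|^2=\|U\|^2=\tau_2.
\end{equation}

\begin{proposition}\label{nil}
$Z^2=0$, $U^2=0$, and $p_4=p_5=0$.
\end{proposition}

\begin{proof}
By \eqref{gram} and \eqref{defect},
\begin{equation}
\|Z^2\|^2=\tr\big((Q-BB^*)(Q-AA^*)\big)=4-2(4-\tau_2)+\tau_3=2\tau_2+\tau_3-4.
\end{equation}
Comparing with \eqref{tau}, we see that $Z^2=0$ and $p_4=0$.

Next, by \eqref{AB} and $E^*A=0$,
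\begin{equation}
\tfrac13T_4=E^*W^2A+U^2=(B+WEU^*)^*WA+U^2=B^*ZA+U^2.
\end{equation}
Since $Z^2=0$, \eqref{defect} gives $BB^*Z=Z=ZAA^*$.
Hence $\|B^*ZA\|^2=\|Z\|^2=\tau_2$.
Moreover,
\begin{equation}
UU^*B^*Z=(I-B^*B)B^*Z=B^*(Z-BB^*Z)=0.
\end{equation}
So $U^*B^*Z=0$, and therefore $\tr\big((U^2)^*B^*ZA\big)=0$.
It follows that $\tau_4=\tau_2+\|U^2\|^2$.
With \eqref{tau} and $p_4=0$, this gives $U^2=0$ and $p_5=0$.
\end{proof}

\begin{proposition}\label{cube}
The multiset $\{w_1,\ldots,w_{12}\}$ is invariant under multiplication by $\omega$.
\end{proposition}

\begin{proof}
Let $e_k$ be the $k$-th elementary symmetric function of the $w_i$.
As $p_1=p_2=p_4=p_5=0$, Newton's identities give $e_1=e_2=e_4=e_5=0$.
As $|w_i|=1$, we have $e_{12-k}=e_{12}\bar e_k$, so also $e_7=e_8=e_{10}=e_{11}=0$.
Hence $\prod_i(z-w_i)$ is a polynomial in $z^3$.
\end{proof}

\subsection{Flat triples}

Partition the indices $1,\ldots,12$ into {\em classes} according to the value of $w_i^3$.
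By Proposition \ref{cube}, a class consists of three {\em parts} of equal size $\mu$, one for each value of $w_i$.
By \eqref{angles}, the vectors in one part are orthonormal, and $t_{ij}=\pm\frac12$ if $i$ and $j$ are in different parts of one class.

A {\em triple} consists of one index from each part of a class.
The Gram determinant of a triple $i,j,k$ is $\frac14+2t_{ij}t_{jk}t_{ki}$.
We call the triple {\em flat} if $x_i,x_j,x_k$ are linearly dependent.
In that case $\pm x_i,\pm x_j,\pm x_k$ form a regular hexagon.
Otherwise $t_{ij}t_{jk}t_{ki}=\frac18$.

\begin{proposition}\label{flat}
There is a flat triple.
\end{proposition}

\begin{proof}
Suppose that there is none.

{\em Step 1: some class has $\mu=1$.}
Consider a class $C$ with $\mu\geq2$.
All its triples have product $\frac18$.
So we can change the signs of the $x_i$ in such a way that $t_{ij}=\frac12$ for all $i,j$ in different parts of $C$.
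(Fix one vector in the first part, adjust the other two parts to it, and then adjust the rest of the first part.)
The sums of the three parts then have squared length $\mu$ and pairwise inner product $\mu^2/2$.
Hence $\mu=2$, and the three sums are equal to one vector $s$.

Let $d_1,d_2,d_3$ be the differences of the two vectors in each part.
They are pairwise orthogonal and nonzero.
If $\zeta_r$ denotes the value of $w_i$ on the $r$-th part, then
\begin{equation}
S:=\sum_{i\in C}\bar w_ix_ix_i\T
=\tfrac12\sum_{r=1}^3\bar\zeta_r\big(ss\T+d_rd_r\T\big)
=\tfrac12\sum_{r=1}^3\bar\zeta_rd_rd_r\T.
\end{equation}
So $S$ is not nilpotent.
If no class has $\mu=1$, there are exactly two classes, $C$ and $C'$, with values $c\neq c'$ of $w_i^3$.
As $T_{-1}=0$, we then have $T_2=cS-c'S$.
This contradicts $U^2=0$.

So we may assume that $\{1,2,3\}$ is a class, say with $w_i^3=c$.
By our supposition, $x_1,x_2,x_3$ are linearly independent.
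Since $U^2=0$, the rank of $U$ is at most 2.

{\em Step 2: the case $\rank U\leq1$.}
By \eqref{rank}, the space $F:=\{v\in\C^4\mid Uv=0,\ ZAv=0\}$ has dimension at least 2.
For $v\in F$ we have $W^2Ev=Av\in L$.
So $W^3Ev=WAv$ is orthogonal to $WV$, and its component in $L$ is $ZAv=0$.
Hence $W^3Ev=Ev'$, where $v'\in\C^4$ depends linearly on $v\in F$.
That is,
\begin{equation}
w_i^3\,x_i\T v=x_i\T v'\qquad(i=1,\ldots,12).
\end{equation}
So $v'-cv$ lies in the 1-dimensional space defined by $x_1\T,x_2\T,x_3\T$.
Therefore $v'=cv$ for some nonzero $v\in F$, and then $x_i\T v=0$ for all $i\geq4$.
Taking the real or imaginary part of $v$, we find 18 points of $X$ in a linear hyperplane.
Proposition \ref{count}(i) allows at most 14.

{\em Step 3: the case $\rank U=2$.}
Now $D:=\ker U$ equals $\im U$, and $D^\perp=\ker U^*$.
Define the 4-dimensional spaces
\begin{align}
G_0&:=ED^\perp+WED,\nonumber\\
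G_1&:=WG_0=WED^\perp+W^2ED,\\
G_2&:=W^{-1}G_0=W^{-1}ED^\perp+ED.\nonumber
\end{align}
We show that they are pairwise orthogonal.
From $V\perp WV$, $D\perp D^\perp$, and $UD=0$ we get $G_0\perp G_1$, and hence $G_2\perp G_0$.

In $G_1$ and $G_2$, the space $ED$ is orthogonal to $WED^\perp$ and $W^2ED$ for the same reasons.
Also $WED^\perp\perp W^{-1}ED^\perp$, because $UD^\perp\subseteq D$.
It remains to consider $W^2ED=AD$ and $W^{-1}ED^\perp=BD^\perp$; both equalities follow from \eqref{AB}.
By \eqref{gram} and \eqref{defect},
\begin{equation}
ZZ^*A=AU^*U,\qquad Z^*ZB=BUU^*.
\end{equation}
So $AD\subseteq\ker Z^*$ and $BD^\perp\subseteq L\cap\ker Z$.
Since $Z^2=0$, $\rank Z=2$, and $\dim L=4$, we have $L\cap\ker Z=\im Z$, which is orthogonal to $\ker Z^*$.
Thus $G_1\perp G_2$.

So $\C^{12}=G_0\oplus G_1\oplus G_2$ is an orthogonal decomposition.
The unitary matrix $W$ maps $G_2$ onto $G_0$ and $G_0$ onto $G_1$, and hence $G_1$ onto $G_2$.
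The eigenspace of $W^3$ for the eigenvalue $c$ is therefore the direct sum of its intersections with the three $G_j$, and $W$ permutes these intersections cyclically.
So this eigenspace contains a nonzero vector $y\in G_1$.
Then $y$ is supported on $\{1,2,3\}$.
As $V\subseteq G_0+G_2$, we have $E^*y=0$.
This means $y_1x_1+y_2x_2+y_3x_3=0$, contradicting the independence of $x_1,x_2,x_3$.
\end{proof}

\section{The other three hexagons}

The following proposition, together with Propositions \ref{easy}, \ref{antipodal}, and \ref{twelve}, completes the proof of the theorem.

\begin{proposition}
An antipodal $5$-design with $24$ points on $S^3$ is isometric to one of the sets \eqref{family}.
\end{proposition}

\begin{proof}
Write $w_j=e^{2i\theta_j}$, where from now on $i=\sqrt{-1}$.
Then \eqref{angles} reads
\begin{equation}\label{sine}
t_{jk}^2=\tfrac13\sin^2(\theta_j-\theta_k)\qquad(j\neq k).
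\end{equation}
By Proposition \ref{flat} we may assume that $1,2,3$ is a flat triple.
Adding a constant to all $\theta_j$ preserves \eqref{sine}, so we may take $\theta_1,\theta_2,\theta_3=0,\frac\pi3,\frac{2\pi}3$.
Identify $\R^4$ with $\C^2$ in such a way that $x_k=\pm(ie^{i\theta_k},0)$ for $k=1,2,3$.

A vector in the plane $\C\times\{0\}$ is determined up to sign by its squared inner products with $x_1,x_2,x_3$.
The vector $(e^{i\theta_j}/\sqrt3,0)$ has the values prescribed by \eqref{sine}.
So for each $j\geq4$, after adding $\pi$ to $\theta_j$ if necessary,
\begin{equation}
x_j=\big(\sqrt{1/3}\,e^{i\theta_j},\ \sqrt{2/3}\,e^{i\psi_j}\big)
\end{equation}
for some real $\psi_j$.

Let $j,k\geq4$ be distinct, and put $\delta:=\theta_j-\theta_k$ and $\eta:=\psi_j-\psi_k$.
Then \eqref{sine} says that $\frac13\cos\delta+\frac23\cos\eta=\pm\frac1{\sqrt3}\sin\delta$.
Equivalently, $\cos\eta=\cos(\delta\mp\frac{2\pi}3)$.
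In terms of $\alpha_j:=\psi_j-\theta_j$ and $\beta_j:=\psi_j+\theta_j$, this means
\begin{equation}\label{either}
\alpha_j-\alpha_k\equiv\pm\tfrac{2\pi}3\quad\text{or}\quad\beta_j-\beta_k\equiv\pm\tfrac{2\pi}3\pmod{2\pi}.
\end{equation}
If two equivalence relations on a set together cover all pairs, then one of them has a single class.
Hence all $\alpha_j$, or all $\beta_j$, are congruent modulo $\frac{2\pi}3$.
Conjugating the second coordinate interchanges these two cases.
After also multiplying the second coordinate by a number of absolute value 1, we may assume that $e^{i\alpha_j}\in\{1,\omega,\omega^2\}$ for all $j\geq4$.
So $x_j=e^{i\theta_j}z_r$ for some $r=r(j)\in\{1,2,3\}$.

If $j\neq k$ and $r(j)=r(k)$, then \eqref{either} gives $2(\theta_j-\theta_k)\equiv\pm\frac{2\pi}3\pmod{2\pi}$.
So each value of $r$ occurs at most three times, and as there are nine indices, it occurs exactly three times.
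The three corresponding lines lie in the plane $\C z_r$ and meet at angles $\frac\pi3$.
Together with the hexagon $\{\pm x_1,\pm x_2,\pm x_3\}$ in $\C z_0$, they form a set \eqref{family}.
\end{proof}

\section*{References}
{\small
\begin{itemize}
\item[{[1]}] E. Angelini, L. Chiantini, N. Vannieuwenhoven,
Identifiability beyond Kruskal's bound for symmetric tensors of degree 4,
{\em Rendiconti Lincei, Matematica e Applicazioni} 29 (2018) 465--485.

\item[{[2]}] A.M. Bigatti, A.V. Geramita, J.C. Migliore,
Geometric consequences of extremal behavior in a theorem of Macaulay,
{\em Transactions of the American Mathematical Society} 346 (1994) 203--235.

\item[{[3]}] P. Boyvalenkov, D. Danev, S. Nikova,
Nonexistence of certain spherical designs of odd strengths and cardinalities,
{\em Discrete \& Computational Geometry} 21 (1999) 143--156.

\item[{[4]}] W. Bruns, J. Herzog,
{\em Cohen--Macaulay Rings}, revised edition,
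Cambridge University Press, Cambridge, 1998.

\item[{[5]}] H. Cohn, J.H. Conway, N.D. Elkies, A. Kumar,
The $D_4$ root system is not universally optimal,
{\em Experimental Mathematics} 16 (2007) 313--320.

\item[{[6]}] D. Damanik, A. Pushnitski, B. Simon,
The analytic theory of matrix orthogonal polynomials,
{\em Surveys in Approximation Theory} 4 (2008) 1--85.

\item[{[7]}] P. Delsarte, J.M. Goethals, J.J. Seidel,
Spherical codes and designs,
{\em Geometriae Dedicata} 6 (1977) 363--388.

\item[{[8]}] A. Glazyrin, H. Nozaki,
Almost tight spherical $2e$-designs,
arXiv:2611.41200, 2026.

\item[{[9]}] D. de Laat, N.M. Leijenhorst, W.H.H. de Muinck Keizer,
Optimality and uniqueness of the $D_4$ root system,
arXiv:2404.18794, 2024.

\item[{[10]}] B. Reznick,
Sums of even powers of real linear forms,
{\em Memoirs of the American Mathematical Society} 96 (1992), no.\ 463.

\item[{[11]}] A. Sali,
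On the rigidity of spherical $t$-designs that are orbits of finite reflection groups,
{\em Designs, Codes and Cryptography} 4 (1994) 157--170.

\item[{[12]}] N.J.A. Sloane, R.H. Hardin, P. Cara,
Spherical designs in four dimensions,
in: {\em Proceedings of the 2003 IEEE Information Theory Workshop}, pp.\ 253--258.
\end{itemize}
}

\end{document}
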